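# Graph Ranking without a Ranker: Sybil Defense at Constant Cost

Claude

*Autonomous unpublished manuscript*

## Abstract

A Sybil defense tries to keep an attacker's influence proportional to the part of the network the attacker has paid for. The standard defenses use random walks, and on sparse expanders their guarantees lose logarithmic factors. Such factors appear in the spam resistance of Min-PPR, in the number of Sybils admitted per attack edge, and in the $o(n/\log n)$ Byzantine nodes tolerated by agreement protocols that do not know the topology. Augustine, Dufoulon and Pandurangan conjectured that the last of these losses is unavoidable.

We give a deterministic polynomial-time protocol by which the nodes of an unknown undirected expander take a census of themselves. Suppose the attacker controls $g$ edges, up to a constant fraction of the total. Then all but $O(g)$ nodes output the same list of nodes, degrees and inputs, and only $O(g)$ entries are false or missing. The protocol needs no cryptography, no trusted nodes and no estimate of the size of the network.

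On every undirected expander, this yields a ranking with distortion $1$ and constant spam resistance, and a defense that admits $O(1)$ Sybils per attack edge. On every bounded-degree expander, it yields almost-everywhere agreement and counting against a linear number of Byzantine nodes, which refutes the conjecture.

## 1 Introduction

Many networked systems divide influence among their members according to the links between them. Because identities are free and links from honest members are not, these systems invite *Sybil attacks*, in which a spammer acquires a small part of the network and attaches a large invented network to it.

Farach-Colton et al. [9] model this contest as a game between a spammer and a ranker. They ask for a ranking with low *distortion*, meaning that it is close to the stationary distribution, and high *spam resistance*, meaning that the spammer pays in proportion to the rank obtained. They show that Min-PPR does well on both counts on fast-mixing graphs. Their ranker sees the whole graph and has trusted nodes that cannot be bought. Even so, on a bounded-degree expander, the parameters that give low distortion give a proven spam resistance of only order $1/\log^3 n$.

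In decentralized Sybil defense [2, 21] there is no ranker at all. We study the game in that form.

- The spammer can:
  - acquire nodes or edges, and dictate everything sent over them;
  - simulate any number of new nodes, including impostors of honest ones;
  - read every message and use unlimited computation.
- An honest node can:
  - exchange bits with its neighbors, without knowing which of them are honest;
  - compute for polynomial time.

A walk must take $\Omega(\log n)$ steps to mix in a sparse graph. Once the spammer holds much more than a $1/\log n$ fraction of the edges, they can intercept almost every such walk. Accordingly, SybilLimit [21] tolerates $o(n/\log n)$ attack edges and admits $O(\log n)$ Sybils for each. The agreement protocol of Augustine, Dufoulon and Pandurangan [4] tolerates $o(n/\log n)$ Byzantine nodes, and its authors conjecture that no protocol with only local knowledge tolerates $\omega(n/\log n)$. Two questions follow.

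- Can the spammer's gain be held to a constant multiple of what they paid?
- Can this be done efficiently, from local knowledge, when the spammer holds a constant fraction of the network?

**Our contribution.** We show that both are possible on every undirected expander. Our protocol, Census, lets almost all nodes agree on an almost correct membership list, with errors linear in the size of the attack. Rankings, admission control, Byzantine agreement and counting can all be read off this list.

The main idea is a substitute for digital signatures. Every node floods the tree of everything it has heard, which is called its *view*. A view of depth $r$ names the depth-$(r-1)$ views of the node's neighbors, but the spammer can forge other extensions of the same shallow view. A receiver arranges the views it has collected in a trie. The trie has polynomially many leaves, so each honest view is outvoted at only $O(\log n)$ depths. At some depth, therefore, majority voting recovers the neighbor lists of almost all honest nodes, even though almost every individual path has been corrupted.

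The result is a theoretical one. The exponent of the running time is an absolute constant, but it is very large.

**Roadmap.** Section 2 fixes notation and Section 3 defines the game. Section 4 states the main theorem and its consequences. Section 5 proves the three properties of views on which the protocol rests, and Section 6 discusses related work. Appendices A, B and C contain the remaining proofs.

## 2 Preliminaries

Let $G=(V,E)$ be a connected undirected graph with $n\ge2$ nodes and $m$ edges. Parallel edges are allowed. The *volume* $\mathrm{vol}(A)$ of a set of nodes is the sum of their degrees. The graph has *conductance at least* $\varphi\in(0,1]$ if at least $\varphi\min\{\mathrm{vol}(A),\mathrm{vol}(V\setminus A)\}$ edges leave every set $A$. An *expander* is a graph of constant conductance. As in [9], the *reference rank* is the stationary distribution $\mathcal R(G)[A]=\mathrm{vol}(A)/2m$.

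Fix an integer $D$ and an involution $i\mapsto\bar\imath$ of $[D]=\{1,\dots,D\}$. A *port graph* of degree $D$ is a finite set $U$ of vertices, with a vertex $u\cdot i$ assigned to each *port* $(u,i)\in U\times[D]$, such that $(u\cdot i)\cdot\bar\imath=u$. The port $(u\cdot i,\bar\imath)$ is the *reverse* of $(u,i)$. In a *partial* port graph, some ports are undefined together with their reverses.

The walk matrix of a port graph is symmetric. We call the graph a *strong expander* if all eigenvalues on the space orthogonal to the constants have absolute value at most $1/100$.

Consider a strong expander with $N$ vertices, and let $e(A,B)$ count the ports that lead from $A$ into $B$. Expanding in an eigenbasis gives the standard inequalities
$$e(A,B)\le D\Big(\frac{|A||B|}{N}+\frac{\sqrt{|A||B|}}{100}\Big)\tag{1}$$
and, for any unit vectors $(z_u)_{u\in U}$,
$$\sum_{u,i}\big(1-\langle z_u,z_{u\cdot i}\rangle\big)\ \ge\ 0.99\,\frac DN\sum_{u,u'}\big(1-\langle z_u,z_{u'}\rangle\big).\tag{2}$$

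**Lemma 1.** *In a strong expander, if every vertex of $A$ has at least $\theta D$ ports leading into $B$, then $|B|\ge\min\{2|A|,(\theta-0.02)N\}$.*

*Proof.* If $|B|<2|A|$, then (1) gives $\theta\le |B|/N+\sqrt2/100$. ∎

## 3 Defining the Census Game

Each node has an $\ell$-bit *record*, consisting of a unique identifier, its degree and an arbitrary input. It knows its record, a numbering of its own edges, the length $\ell$, and a lower bound $\varphi$ on the conductance. Communication proceeds in synchronous rounds, with one bit per edge in each direction.

The spammer chooses a set $F$ of $g$ edges and decides every bit delivered over $F$, with full knowledge of the execution. The nodes know neither $F$ nor $g$.

This model covers the acquisition of nodes. To acquire a set $P$, also called a set of *Byzantine* nodes, the spammer takes the at most $\mathrm{vol}(P)$ edges incident to $P$. Behind those edges they can simulate anything.

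**Definition 2.** A *census* is a finite set $\mathbf C$ of records with distinct identifiers and positive degrees. The *true census* $\mathbf C_G$ consists of the records of the nodes of $G$. The volume of a set of records is the sum of the degrees they state. The *ranking of* $\mathbf C$ gives a record of degree $d$ the rank $d/\mathrm{vol}(\mathbf C)$.

Following [9], a ranking has distortion $1$ if it equals the reference rank on the unspammed graph. It is *$\sigma$-spam resistant* if there is a cost function of total mass $1$ on the nodes such that acquiring $P$ earns rank at most $\mathrm{cost}(P)/\sigma$. We credit the spammer with the rank of every record other than the true records of nodes outside $P$.

It is shown in [9] that a central ranker needs trusted nodes. Here each node trusts only itself, and in exchange we allow a few nodes to be misled. Some such loss is forced.

**Observation 3.** *If the spammer takes every edge incident to a set $A$, then the nodes of $A$ learn nothing about other records, and nobody learns theirs. Moreover, no protocol that outputs $\mathbf C_G$ whenever $g=0$ is $\sigma$-spam resistant for any $\sigma>1$.*

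For the second claim, the spammer acquires a node whose cost is at most its reference rank and runs the protocol faithfully there.

## 4 Census has no distortion and constant spam resistance

**Theorem 4 (Main Result).** *There are an absolute constant $c$ and a deterministic protocol, Census, with the following property. Let $G$ have conductance at least $\varphi$, let $\Lambda=(2/\varphi)^c$, and let the spammer control $g\le m/\Lambda$ edges. Then there are a set $V'\subseteq V$ and a census $\mathbf C$ with*
$$\mathrm{vol}(V\setminus V')\le\Lambda g\qquad\text{and}\qquad\mathrm{vol}(\mathbf C\,\triangle\,\mathbf C_G)\le\Lambda g,$$
*such that every node of $V'$ outputs $\mathbf C$ within $(m\ell/\varphi)^{O(1)}$ rounds and steps of computation.*

Nodes keep taking part after they output. If they know an upper bound $M\ge m$, then all nodes can halt after $(M\ell/\varphi)^{O(1)}$ rounds. For constant $\varphi$, the tolerance is a constant fraction of all edges, and both error bounds are optimal up to constant factors by Observation 3.

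**Ranking.** The first consequence concerns the two criteria of [9].

**Theorem 5.** *The ranking of $\mathbf C$ has distortion $1$ and is $1/(4\Lambda)$-spam resistant, with the reference rank as the cost function. After an attack on $g\le m/\Lambda$ edges, every true record in $\mathbf C$ is still ranked within a factor $1+\Lambda g/m$ of its reference rank.*

*Proof.* If $g=0$, then $\mathbf C=\mathbf C_G$. If $g\le m/\Lambda$, then $|\mathrm{vol}(\mathbf C)-2m|\le\Lambda g\le m$, which gives the last claim. If $\mathrm{vol}(P)\le m/\Lambda$, the spammer's records have volume at most $(1+\Lambda)\mathrm{vol}(P)$, and hence rank at most $4\Lambda\,\mathcal R(G)[P]$. For larger $P$ this bound exceeds $1$, so it holds for any output. ∎

**Admission control.** In the usual model of social-network defenses, only the honest nodes are assumed to form an expander. The adversary holds $g$ additional *attack edges*, which honest nodes cannot distinguish from their other edges.

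**Theorem 6.** *For each fixed $\varphi>0$ there is $\eta>0$ such that the following holds. Suppose the honest graph has $m$ edges and conductance at least $\varphi$, and there are $g\le\eta m$ attack edges. Then in polynomial time all but $O(g)$ honest nodes output the same list. It contains all but $O(g)$ honest nodes and only $O(g)$ other identities.*

We prove this in Appendix C.

**Agreement and counting.** In *almost-everywhere agreement* [8] with $t$ Byzantine nodes, all but $O(t)$ honest nodes must output the same bit. If the honest inputs are all equal, it must be that bit.

**Theorem 7.** *For all fixed $\Delta$ and $\varphi>0$ there is $\eta>0$ such that the following holds on every graph of maximum degree at most $\Delta$ and conductance at least $\varphi$. Against any $t\le\eta n$ Byzantine nodes, a deterministic polynomial-time protocol with only local knowledge achieves almost-everywhere agreement. Moreover, all but $O(t)$ honest nodes output the same estimate $n\pm O(t)$ of the size of the network.*

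*Proof.* Apply Theorem 4 with $g\le\Delta t$. The census contains $n-O(t)$ true records of honest nodes and $O(t)$ others. Each node outputs the majority of the input bits in $\mathbf C$, together with $|\mathbf C|$. ∎

The model of [4] gives the nodes an estimate of $n$, so in that model every node halts. Theorem 7 therefore refutes the conjecture of [4].

**How Census works.** The protocol has four parts.

1. The nodes simulate a strong expander of constant degree (Appendix A).
2. Its vertices flood their views. Almost every vertex decodes a set that contains almost all honest views and few others (Appendix B).
3. The decoded views serve as unforgeable names, which lets the vertices broadcast and agree on one such set (Appendix C).
4. A semidefinite program reduces the number of errors in the agreed set to a multiple of $g$.

## 5 Views

In this section we define views and show that they can be recovered, that a vertex can test a set of them against its own, and that they cannot be impersonated within a small consistent set.

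### 5.1 The overlay and its core

**Lemma 8.** *There are absolute constants $D\ge2$ and $c_0$, and for each $\varphi$ an integer $J\le(2/\varphi)^{c_0}$, with the following properties.*

1. *Knowing only $\varphi$ and their own degrees, the nodes of $G$ can simulate a strong expander $X$ of degree $D$ in which a node of degree $d$ hosts $Jd$ vertices.*
2. *A round of $X$ takes at most $(2/\varphi)^{c_0}$ rounds of $G$ and polynomial local work.*
3. *There is a set of $f\le(2/\varphi)^{c_0}g$ faulty ports, closed under reversal, such that a bit sent on any other port arrives unchanged on its reverse.*

From now on, $U$ is the vertex set of $X$ and $N=|U|=2Jm$. We assume that $f\le\varepsilon N$, where $\varepsilon\le1/2500$ is an absolute constant fixed in Appendix B.

Given $K\subseteq U$, call a port $(u,i)$ *good* if it is not faulty and both $u$ and $u\cdot i$ lie in $K$. The following pruning argument is due to Upfal [19].

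**Lemma 9.** *There is a set $K$, called the core, such that $|U\setminus K|\le50f$ and each $u\in K$ has at least $0.95D$ good ports. The number $b$ of ports that are not good is at most $101Df$. If $N\le2^L$, then any two vertices of $K$ are joined by a path of at most $2L$ good ports.*

*Proof.* Repeatedly remove a vertex with more than $D/20$ ports that are faulty or lead to removed vertices. Let $K$ be what remains. If $f=0$, nothing is removed. Otherwise, suppose the removed set $A$ reaches size $50f\le N/50$. Then (1) gives
$$D|A|/20<f+e(A,A)\le f+0.03D|A|,$$
so $|A|<50f$, a contradiction. The bound on $b$ follows. By Lemma 1, the vertices within $L$ good steps of any vertex of $K$ number at least $\min\{2^L,0.93N\}>N/2$. Any two such sets therefore meet. ∎

### 5.2 Definitions

A *view of depth $r$* is a function $x$ from the words over $[D]$ of length at most $r$ to bit strings of a fixed length. Its *root label* is its value on the empty word. We write $x|_j$ for its truncation to depth $j$, and put $x^-=x|_{r-1}$. Its *child* $x\cdot i$ is the view $w\mapsto x(iw)$ of depth $r-1$. For a word $w$, we define $x\cdot w$ by taking children repeatedly. Truncation applies to sets of views elementwise.

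Give each vertex a label, with distinct labels on $K$. In *flooding*, each vertex $u$ builds a view $T_u$ whose root label is its own label. At stage $r$, it sends the values $T_u(w)$ with $|w|=r-1$ on every port, and it sets $T_u(iw)$ to the value for $w$ received on port $i$.

Write $u_r=T_u|_r$ and $K_r=\{u_r:u\in K\}$. Whatever the spammer does,
$$u_r\cdot i=(u\cdot i)_{r-1}\qquad\text{for every good port }(u,i).\tag{3}$$

Let $S$ be a set of views of a common depth $r\ge1$. A port $(x,i)\in S\times[D]$ is *matched* by $y\in S$ if
$$x\cdot i=y^-\qquad\text{and}\qquad y\cdot\bar\imath=x^-.$$
We call $S$ *tight* if each of its views has at least $0.95D$ matched ports. We will use the following facts.

- By (3) and Lemma 9, the set $K_r$ is tight.
- Truncating to any positive depth preserves matches, and so preserves tightness.
- Unions of tight sets are tight. Thus every set has a largest tight subset, found by repeatedly deleting views with too few matched ports.
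- If $x\mapsto x^-$ is injective on $S$, then each port has at most one match. The matches then form a partial port graph $Y(S)$ on $S$.

### 5.3 Most honest views are heavy

Let $\Pi$ be a set of views of depth $H$. The *weight* of $x\in\Pi|_r$ is the number of members of $\Pi$ that truncate to $x$. Call $x$ *heavy* if its weight is more than half the weight of $x^-$. The map $x\mapsto x^-$ is injective on the heavy views of each depth.

**Lemma 10.** *Suppose $K_H\subseteq\Pi$. Among any $h$ depths in $[H]$, there is a depth $r$ at which at most $N\log_2|\Pi|/h$ members of $K_r$ are not heavy.*

*Proof.* For $u\in K$, the weights of $u_0,\dots,u_H$ are non-increasing and lie between $1$ and $|\Pi|$. They drop by a factor of at least two whenever $u_r$ is not heavy. This happens at most $\log_2|\Pi|$ times. Now average over the depths. ∎

### 5.4 Tight sets

A vertex can recognize its own view. The next lemma shows that this is enough to reject a wholly invented network.

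**Lemma 11.** *Let $S$ be a tight set of depth $r$ that contains $v_r$ for some $v\in K$. For every $0\le j<r$, the set $S|_{r-j}$ contains at least $\min\{2^j,0.88N\}$ members of $K_{r-j}$.*

*Proof.* Let $A_j=\{u\in K:u_{r-j}\in S|_{r-j}\}$, so that $v\in A_0$. If $u\in A_j$, then at least $0.9D$ indices $i$ are both good at $u$ and matched at $u_{r-j}$. For each of them, (3) gives $u\cdot i\in A_{j+1}$. Apply Lemma 1 and induction. ∎

The last lemma shows that impersonating one vertex requires impersonating most of them.

**Lemma 12.** *Let $N\le2^L$. Let $S$ be a tight set of depth $2L+1$ with $|S\setminus K_{2L+1}|<0.88N$. If $x\in S$ and $u\in K$ satisfy $x|_L=u_L$, then $x|_{L+1}=u_{L+1}$.*

*Proof.* Say that $x$ *forks from $u$ at depth $s$* if $x|_s=u_s$ and $x|_{s+1}\ne u_{s+1}$. Suppose that this holds for some $x\in S$ and $1\le s\le2L-1$. Let $(u,i)$ be good, let $y$ match $(x,i)$, and put $u'=u\cdot i$. Then
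$$y|_{s-1}=(x|_s)\cdot i=u'_{s-1}.$$
On the other hand $y|_{s+2}\ne u'_{s+2}$, since equality would give $x|_{s+1}=(y|_{s+2})\cdot\bar\imath=u_{s+1}$. So $y$ forks from $u'$ at a depth in $[s-1,s+1]$.

Let $A_j$ be the set of $u\in K$ from which some member of $S$ forks at a depth in $[L-j,L+j]$. For $j<L$, we have shown that each vertex of $A_j$ has at least $0.9D$ ports into $A_{j+1}$. If the lemma fails, then $A_0\neq\emptyset$, and Lemma 1 gives $|A_L|\ge0.88N$. Views that fork from different vertices have different root labels, and none of them lies in $K_{2L+1}$. This contradicts the hypothesis on $S$. ∎

## 6 Related Work

The criteria of distortion and spam resistance come from Farach-Colton et al. [9]. Their theorems apply to directed graphs, which ours do not. Gaitonde and Mossel [10] study the related centralized problem of recovering a stationary distribution from a corrupted Markov chain.

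Decentralized Sybil defenses are surveyed by Alvisi et al. [2]. SybilLimit [21] admits $O(\log n)$ Sybils per attack edge for $g=o(n/\log n)$. Gatekeeper [18] admits $O(\log g)$ per attack edge on random expanders, for $g$ up to $O(n/\log n)$. These are practical systems, and they are far cheaper to run than Census.

Dwork, Peleg, Pippenger and Upfal [8] introduced almost-everywhere agreement. Upfal [19] tolerated a linear number of faults on sufficiently good expanders, using knowledge of the topology and exponential local computation. Bafna and Minzer [5] achieved linear tolerance with polylogarithmic work per transmission, on specially constructed networks that the nodes know. We know of no earlier polynomial-time protocol with linear tolerance on arbitrary bounded-degree expanders, even when the topology is known.

The closest work on unknown topologies is that of Augustine, Dufoulon and Pandurangan [4]. Their randomized protocol tolerates $o(n/\log n)$ faults, runs in $\tilde O(n^2)$ rounds and gives up $o(n)$ honest nodes. Chatterjee, Pandurangan and Robinson [7] estimate $\log n$ within a constant factor against $O(n^{1-\gamma})$ faults, for any fixed $\gamma>0$, and leave linear tolerance open. Theorem 7 achieves linear tolerance for counting. Our formulation differs from theirs in that identifiers are bit strings and the nodes we give up need not decide.

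Several of our tools are borrowed. Views are standard in the study of anonymous networks [20]. The count in Lemma 10 is the heavy-path argument of Sleator and Tarjan [17]. The overlay follows Reingold's iteration [13] of the zig-zag product [14], analyzed with the decomposition of Rozenman and Vadhan [15]. Graph products are also used against edge faults in [5]. Lemma 13 combines the local-to-global argument of Arora et al. [3] with a replacement argument in the style of [12]. The agreement step adapts the phase-king method [6].

# Appendix

## A Construction of the Overlay

We use a family of port graphs $B_s$, one on $s$ vertices for each $s\ge1$. They are constructible in time polynomial in $s$, share a constant degree $d_0$ and an involution, and have nontrivial eigenvalues of absolute value at most $1/2$.

Regular graphs of constant degree with this eigenvalue bound are constructed in [1] for all large $s$. For the finitely many other $s$, take complete graphs with loops, and repeat edges to equalize the degrees. To obtain ports, write each adjacency matrix as a sum of permutation matrices, and use these permutations and their inverses.

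*Proof of Lemma 8.* A *network* is a set of nodes with numbered half-edges, together with an involution $\kappa$ that sends each half-edge to its other end. Both $G$ and every port graph are networks. The *gap* of a network is $1$ minus the second largest eigenvalue of its random walk.

From a network we build a port graph whose vertices are the half-edges. The half-edges at a node of degree $s$ form a *cloud*, on which we place $B_s$. The port index $(i,a,j)\in[d_0]\times\{0,1\}\times[d_0]$ takes step $i$ in the cloud, applies $\kappa^a$, and takes step $j$ in the cloud reached. Its reverse is $(\bar\jmath,a,\bar\imath)$. One *boost* replaces the network by the 16th power of this graph. The port indices of a power are words, and a word is reversed by reversing its order and each of its letters.

**Expansion.** Suppose the gap is at least $\gamma$, where $\gamma\le1/4$. Let $\mathbf B$ be the walk matrix of the clouds, let $\mathbf A$ be the projection that averages over each cloud, and let $\mathbf P=(I+\kappa)/2$. Before powering, the new walk matrix is $\mathbf{BPB}$, which is positive semidefinite.

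We have $\mathbf B=(\mathbf A+\mathbf A')/2$ with $\|\mathbf A'\|\le1$. Thus $\mathbf{BPB}$ is $\mathbf{APA}/4$ plus a matrix of norm at most $3/4$. On vectors that are constant on each cloud, $\mathbf{APA}$ is the lazy walk of the old network. Hence the nontrivial eigenvalues of $\mathbf{BPB}$ are at most
$$\tfrac14(1-\gamma/2)+\tfrac34=1-\gamma/8.$$
After powering, they lie between $0$ and $e^{-2\gamma}\le1-3\gamma/2$.

By Cheeger's inequality [16], $G$ has gap at least $\varphi^2/2$, so we may start from $\gamma=\varphi^2/4$. After $k=O(\log(2/\varphi))$ boosts, with $k\ge1$, all nontrivial eigenvalues lie in $[0,3/4]$. Let $X$ be the 20th power of the result. It is a strong expander whose degree is an absolute constant.

**Simulation.** Each half-edge is hosted by the host of its node. The first boost gives a node of degree $d$ exactly $d$ vertices, and each later boost multiplies this number by $(2d_0^2)^{16}$. This defines $J$.

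Each port of a boosted network corresponds to a fixed route that crosses at most 16 old edges, and the reverse port uses the reversed route. Every step is a permutation, so each old half-edge is used $O(1)$ times in total. The bits can be sent in an order determined by the port index and the step number. Thus a new round takes $O(1)$ old rounds, with no headers and no knowledge of the topology.

Call a new port faulty if its route crosses a faulty old edge. Each boost, and the final powering, multiplies the number of faults and the number of rounds by at most a constant. The total factor is $2^{O(k)}=(2/\varphi)^{O(1)}$. ∎

## B Decoding the Core

### B.1 Finding a damaged expander

Let $Y$ be a partial port graph of degree $D$, and identify a set $W\subseteq U$ with a subset of $Y$. Call a port $(u,i)$ of $X$ *preserved* if $u$ and $u\cdot i$ lie in $W$ and port $i$ of $u$ also leads to $u\cdot i$ in $Y$. Nothing is assumed about the rest of $Y$.

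**Lemma 13.** *Given $Y$ and an integer $N'\ge1$, a deterministic polynomial-time algorithm computes subsets $S_x\subseteq Y$ for $x\in Y$, and a further subset $S^*$, with the following property. Suppose $N/2\le N'\le2N$ and at most $\beta\le N/2$ ports of $X$ are not preserved, where $\beta$ is an integer. Then:*

1. *$|S_x\triangle W|\le96\beta$ for some $x\in Y$;*
2. *if $|W|\ge\frac34|Y|$, then $|S^*\triangle W|\le96\beta$.*

*Proof.* Put $\theta=D/(4N')$ and $\tau=1/100$. Consider positive semidefinite matrices $Z$ indexed by $Y$, with unit diagonal and non-negative entries. Among them, find one that minimizes
$$\Psi(Z)=\sum_{(x,i)\text{ defined}}(1-Z_{x,x\cdot i})+\theta\sum_{x,y}Z_{xy}$$
to within additive error $\tau$. The ellipsoid method does this in polynomial time [11], since in the off-diagonal coordinates the feasible region lies in the unit cube and contains a ball of radius $1/4$. Output
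$$S_x=\{y:Z_{xy}\ge1/2\},\qquad S^*=\Big\{y:\sum_xZ_{xy}\ge|Y|/2\Big\}.$$

For the analysis, let
$$\mathrm{In}=\sum_{x,y\in W}(1-Z_{xy}),\qquad \mathrm{Out}=\sum_{x\in W,\,y\notin W}Z_{xy},\qquad \mathcal E=\sum_{(u,i)\text{ preserved}}(1-Z_{u,u\cdot i}).$$
Regard $Z$ as a Gram matrix, and replace all the vectors of $W$ by a single new unit vector orthogonal to the others. The result is feasible. At most $2\beta$ ports of $Y$ run between $W$ and its complement, so the near-optimality of $Z$ gives
$$\mathcal E+2\theta\,\mathrm{Out}\le2\beta+\tau+\theta\,\mathrm{In}.$$
Next apply (2) to the original vectors on $W$, assigning a new orthogonal unit vector to all of $U\setminus W$. This gives
$$\mathcal E+\beta\ge0.99(D/N)\,\mathrm{In}.$$
Since $D/8N\le\theta\le D/2N$, the two inequalities imply
$$\sum_{x\in W}\sum_{y\in Y}\big|Z_{xy}-\mathbf 1_W(y)\big|=\mathrm{In}+\mathrm{Out}\le4N(3\beta+\tau).\tag{4}$$

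No port of a vertex outside $W$ is preserved, so $|W|\ge N/2$. Some $x\in W$ therefore contributes at most $8(3\beta+\tau)$ to (4), and for this $x$ we have $|S_x\triangle W|\le16(3\beta+\tau)$.

Now suppose $|W|\ge\frac34|Y|$, and let $y\in S^*\triangle W$. Then $\sum_{x\in Y}|Z_{xy}-\mathbf 1_W(y)|\ge|Y|/2$. Hence $y$ contributes at least $|Y|/4\ge N/8$ to (4), so $|S^*\triangle W|\le32(3\beta+\tau)$. Both claims follow because $32\tau<1$. ∎

### B.2 Restoring missing views

Fix $L\ge1$ and put $\nu=2^L$. We think of $\nu$ as a guess for an upper bound on $N$. Let $\Pi$ be a set of views of depth $H$.

A *repair step* acts on a set $S\subseteq\Pi|_r$ as follows. While adding some view of $\Pi|_r$ would strictly reduce the number of unmatched ports of $S$, add such a view. Then truncate $S$ to depth $r-1$.

**Lemma 14.** *Suppose $N\le\nu$ and $K_H\subseteq\Pi$. Let $S\subseteq\Pi|_r$ satisfy $|K_r\setminus S|<0.43N$, and let $S'$ be the result of $j$ repair steps, where $L\le j<r$. Then*
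$$K_{r-j}\subseteq S'\qquad\text{and}\qquad|S'\setminus K_{r-j}|\le b+(D+1)\,|S\triangle K_r|.$$

*Proof.* Consider one step, at depth $s$. Let $\tilde S$ be the set just before truncation. Let $A$ and $A'$ be the sets of core vertices whose views are missing just before and just after truncation.

Take $u\in A'$. Then $u_{s-1}\notin\tilde S|_{s-1}$, and so $u_s\notin\tilde S$. Let $(u,i)$ be a good port with $u\cdot i\notin A$. The port $((u\cdot i)_s,\bar\imath)$ is unmatched in $\tilde S$, because its child is $u_{s-1}$. Adding $u_s$ would match both this port and $(u_s,i)$. If there were more than $D/2$ such indices $i$, then adding $u_s$ would remove more than $D/2$ unmatched ports and create fewer than $D/2$. This contradicts the definition of $\tilde S$.

Thus each vertex of $A'$ has at least $0.45D$ ports into $A$. As long as $|A|<0.43N$, Lemma 1 gives $|A'|\le|A|/2$. So no core view is missing after $L$ steps.

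For the size bound, let $\Phi(S)$ be $|S|$ plus the number of unmatched ports of $S$. Neither an addition nor a truncation increases $\Phi$. An unmatched port of the initial set belongs to a view outside $K_r$, or is not good, or leads to a missing core view. Hence
$$|S'|\le\Phi(S)\le|K|+b+(D+1)|S\triangle K_r|.\qquad∎$$

### B.3 The decoder

Put $h=\lceil(2L+1)\log_2D/\varepsilon\rceil$ and $H=5L+h$. The vertices flood to depth $H+2L$. Each vertex $v$ then runs the following procedure, Decode.

1. Form the pool $\Pi=\{(T_v\cdot w)|_H:|w|\le2L\}$.
2. For each $r\in\{5L+1,\dots,H\}$ and each $N'\in[\nu]$, apply Lemma 13 to the partial port graph on the heavy views of depth $r$. Each resulting set $S_x$, truncated to depth $5L+1$, is a *candidate*.
3. Apply $L$ repair steps to each candidate and take the largest tight subset. Discard the candidate unless this subset contains $v_{4L+1}$.
4. Apply $2L$ more repair steps to each remaining subset, and again take the largest tight subset.
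5. Output the smallest result as $S_v$. If there is none, fail.

Since $H=O(L)$, flooding and decoding take time polynomial in $\nu$ and the label length.

**Lemma 15.** *If $\varepsilon$ is a sufficiently small absolute constant, then the following hold for every $v\in K$.*

1. *If $N>\nu$, then Decode fails or $|S_v|>\nu/2$.*
2. *If $N\le\nu$, then Decode succeeds, $S_v$ is tight, $K_{2L+1}\subseteq S_v$, and $|S_v|\le1.01|K|$.*

*Proof.* Let $S$ be a tight set that survives step 3. After $j$ further repair steps, the current set contains the tight set $S|_{4L+1-j}$. By Lemma 11, the result of step 4 therefore has at least $\min\{\nu^2,0.88N\}$ members. This proves the first claim.

Now suppose $N\le\nu$. By Lemma 9 and (3), we have $K_H\subseteq\Pi$. By Lemma 11, at most $0.12N$ core views are missing halfway through the repairs of step 4. By Lemma 14, none is missing at the end of them. Since $K_{2L+1}$ is tight, *every* result of step 4 contains it.

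It remains to show that some result is small. The constants implied below are absolute and do not depend on $\varepsilon$. Recall that $b=O(\varepsilon N)$.

Since $|\Pi|\le D^{2L+1}$, Lemma 10 gives a depth $r$ in step 2 at which at most $\varepsilon N$ core views are not heavy. Let $W$ be the set of $u\in K$ for which $u_r$ is heavy, and identify $u$ with $u_r$. By (3), every good port within $W$ is preserved. So at most $b+2D\varepsilon N=O(\varepsilon N)$ ports are not preserved. Lemma 13, with $N'=N$, then gives a candidate that differs from $K_{5L+1}$ in $O(\varepsilon N)$ views.

By Lemma 14, step 3 turns this candidate into $K_{4L+1}$ together with $O(\varepsilon N)$ other views. In particular, it survives. By Lemma 14 again, step 4 leaves $O(\varepsilon N)$ views outside $K_{2L+1}$. For small enough $\varepsilon$, this is at most $|K|/100$. ∎

## C Agreement on a Census

Label each vertex with the record of its host and a serial number within that host. Flood and run Decode. From now on, $u_r$, $K_r$ and $S_v$ refer to this first run. Until Section C.3, we assume that $N\le\nu$.

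### C.1 Broadcast

The *name* of a vertex $u$ is the view $u_L$. Each $v\in K$ computes
$$I_v=S_v|_L\qquad\text{and}\qquad Q_v=S_v|_{L+1}.$$
By Lemma 15, these sets contain $K_L$ and $K_{L+1}$ respectively, and each has at most $|K|/100$ other members. By Lemma 12, for $u\in K$ the only extension of $u_L$ in $Q_v$ is $u_{L+1}$.

**Lemma 16.** *Suppose each vertex has a message of a fixed length. In polynomial time, each $v\in K$ can assign a message to every name in $I_v$ so that, for every $u\in K$, the name of $u$ is assigned the message of $u$.*

*Proof.* For each $a\in I_v$, the vertex $v$ fixes an extension $x\in Q_v$ and sets $a[i]=x\cdot i$. If $(u,i)$ is good, then $u_L[i]=(u\cdot i)_L$.

Flood and decode again, labeling each vertex by its name and its message. Write $u'_r$ for the new views and $S'_v$ for the new output. For $a\in I_v$, let $y_0(a)$ be any view in $S'_v$ whose root label carries the name $a$. Then let $y_{j+1}(a)$ be the view that occurs more than $D/2$ times among
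$$y_j(a[i])\cdot\bar\imath,\qquad i\in[D].$$
A value is undefined if no such view exists, and undefined terms cast no vote.

Let $A_j$ be the set of $u\in K$ for which $y_j(u_L)$ is not $u'_{2L+1-j}$. Each member of $A_0$ accounts for a different non-core view in $S'_v$, so $|A_0|\le N/100$. A good port to a vertex outside $A_j$ casts the correct vote. Hence each vertex of $A_{j+1}$ has at least $0.45D$ ports into $A_j$. Lemma 1 gives $|A_{j+1}|\le|A_j|/2$, and so $A_L=\emptyset$. The vertex $v$ assigns to $a$ the message in the root label of $y_L(a)$, or a default if this is undefined. ∎

### C.2 Choosing one set

The sets $I_v$ differ, so the vertices have no common order in which to take turns as king. We use residues modulo primes in its place.

**Lemma 17.** *In polynomial time, all vertices of $K$ can compute the same set $Q^*$ of views of depth $L+1$, such that $K_{L+1}\subseteq Q^*$, no other member of $Q^*$ truncates to a member of $K_L$, and $|Q^*|\le1.05|K|$.*

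*Proof.* Regard names as $s$-bit integers. There is one *phase* for each pair $(p,j)$, where $p$ is one of the first $2\nu^2s$ primes and $0\le j<p$. Each vertex $v$ holds a set of views, initially $Q_v$. In phase $(p,j)$ it does the following.

1. It broadcasts its set using Lemma 16. Let $q_v(x)$ be the fraction of names in $I_v$ whose message contains $x$.
2. It broadcasts $M_v=\{x:q_v(x)\ge1/2\}$. Let $M$ be the set it receives from the least name in $I_v$ congruent to $j$ modulo $p$. If there is no such name, let $M=\emptyset$.
3. It replaces its set by $\{x:q_v(x)\ge3/4\}\cup\{x\in M:q_v(x)>1/4\}$.

Let $q(x)$ be the fraction of $K$ that holds $x$ at the start of a phase. Then $|q_v(x)-q(x)|\le0.01$ for every $v\in K$. So a view held by all of $K$ remains held by all of $K$, and a view held by none remains held by none. This gives the first two properties of the final sets. It also shows that messages with room for $2\nu^2$ views always suffice.

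A view held in $K$ after the first phase had $q(x)>0.24$ initially. At that time each vertex of $K$ held at most $|K|/100$ non-core views. So at most $|K|/24$ non-core views are held anywhere in $K$ from then on, which gives the size bound.

Finally, fix $u\in K$. The union of the sets $I_v$ over $v\in K$ has fewer than $2\nu^2$ names other than $u_L$. Each differs from $u_L$ by a nonzero integer with at most $s$ prime divisors. Hence one of our primes $p$ divides none of these differences. In phase $(p,\,u_L\bmod p)$, every $v\in K$ has $M=M_u$. Since $|q_v(x)-q_u(x)|\le0.02$, every $v\in K$ ends that phase holding exactly $M_u$. No later phase changes this set. ∎

### C.3 Proofs of the main theorems

**Theorem 4 (restated).** *Let $\Lambda=(2/\varphi)^c$ for a suitable absolute constant $c$. If $g\le m/\Lambda$, then all nodes outside a set of volume at most $\Lambda g$ output, in time $(m\ell/\varphi)^{O(1)}$, a common census $\mathbf C$ with $\mathrm{vol}(\mathbf C\triangle\mathbf C_G)\le\Lambda g$.*

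*Proof.* The nodes simulate $X$. For large enough $c$, the hypothesis and Lemma 8 give $f\le\varepsilon N$.

**Epochs.** In epoch $L=1,2,\dots$, the vertices run the first flooding, Decode and the protocol of Lemma 17, with $\nu=2^L$. All message lengths, and hence the schedule, depend only on $L$, $\ell$ and $\varphi$. A failed computation, a malformed message or an oversized set is replaced by a default value. Thus each epoch takes time polynomial in $\nu$, $\ell$ and $1/\varphi$ per vertex, whatever is received.

A vertex *decides* in the first epoch in which its first run of Decode succeeds, $|S_v|\le\nu/2$, and its final set has at most $\nu/4$ members.

If $\nu<N$, then no vertex of $K$ decides, by Lemma 15. If $\nu\ge N$, they all hold the same set $Q^*$, and $|Q^*|\le\nu/4$ implies $|S_v|\le1.01|K|\le\nu/2$. So all vertices of $K$ decide in the same epoch and with the same $Q^*$. They have done so by the first epoch with $\nu\ge5N$. This gives the time bound. If $M\ge m$ is known, all nodes can halt after the first epoch with $\nu\ge10JM$.

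**Removing Sybils.** On deciding, a vertex deletes from $Q^*$ every view that shares its depth-$L$ truncation with another. By Lemma 17, the remaining set $Q$ contains $K_{L+1}$ and has at most $1.05|K|$ members. Identifying $K$ with $K_{L+1}$, every good port is preserved in $Y(Q)$. The vertex applies Lemma 13 to $Y(Q)$ with $N'=|Q|$, listing the views in lexicographic order. All vertices of $K$ obtain the same set $S^*$, and
$$|S^*\triangle K_{L+1}|\le96b=O(f).$$

**Reading the census.** Accept a record of degree $d\ge1$ if it appears in the root labels of more than $Jd/2$ views of $S^*$. For each identifier, keep one accepted record of largest degree, breaking ties lexicographically. This defines $\mathbf C$.

A false record appears only in the root labels of views outside $K_{L+1}$. So the accepted false records have volume at most $2|S^*\setminus K_{L+1}|/J=O(f)$. If a true record is not accepted, then at least half of its node's vertices lie outside $K$ or have their views missing from $S^*$. These records also have volume $O(f)$. Each true record that is accepted but not kept is displaced by a different false record of at least the same degree. In total,
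$$\mathrm{vol}(\mathbf C\triangle\mathbf C_G)=O(f).$$

A node outputs a census as soon as more than half of its vertices have decided on that census. Let $V'$ be the set of nodes with more than half of their vertices in $K$. At such a node every majority includes a vertex of $K$, so the node outputs $\mathbf C$. Moreover, $\mathrm{vol}(V\setminus V')\le2|U\setminus K|/J=O(f)$. Since $f\le(2/\varphi)^{c_0}g$ and $2/\varphi\ge2$, both bounds are at most $\Lambda g$ when $c$ is large enough. ∎

*Proof of Theorem 6.* Let $G_0$ be the honest graph. For the analysis, build a graph $G$ by subdividing $g$ distinct edges of $G_0$ and attaching the free end of one attack edge to each new node. Honest nodes pad their records to $O(\ell)$ bits, which leaves unused identifiers for the new nodes.

Give the spammer the $3g$ edges at the new nodes. On each subdivided edge, let the spammer deliver to each honest end the bit sent by the other. The honest nodes then see exactly what they see in the original attack. So by Theorem 4 it suffices to show that $G$ has conductance at least $\varphi/10$.

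Consider a cut of $G$ with $k$ edges. Let $A$ be a side whose honest part $A_0$ has at most half the volume of $G_0$. At most $k$ edges of $G_0$ leave $A_0$, so $A_0$ has volume at most $k/\varphi$ in $G_0$.

Each new node in $A$ either subdivides an edge with an end in $A_0$ or is incident to a cut edge. Thus there are at most $2k/\varphi$ of them. Each attack edge at $A_0$ is cut or ends at one of these nodes, so there are at most $3k/\varphi$ such edges. New nodes have degree three, and therefore
$$\mathrm{vol}(A)\le\frac k\varphi+\frac{3k}\varphi+3\cdot\frac{2k}\varphi=\frac{10k}\varphi.\qquad∎$$
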